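\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label=\textnormal{(\arabic*)}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hq}{\mathbf{H}}
\newcommand{\Lq}{\mathbf{L}}
\newcommand{\Ren}{\mathcal{R}}
\newcommand{\Att}{\mathcal{A}}
\newcommand{\Ban}{\mathcal{B}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Ws}{\mathcal{W}^s_{\mathrm{loc}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar\partial}

\title[Hyperbolicity of the renormalization horseshoe]{Hyperbolicity of the renormalization horseshoe of critical quasicircle maps}
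\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lim proved that the periodic points of renormalization of critical quasicircle maps are hyperbolic. We prove that the whole renormalization horseshoe of bounded type is uniformly hyperbolic with exactly one unstable direction, for all inner and outer criticalities $d_0,d_\infty\ge2$. The operator is the classical renormalization of commuting pairs, and we show that on suitable domains such pairs form a Banach manifold. As consequences, local conjugacy classes of bounded type have codimension exactly one, and the model family of rational maps with Herman curves crosses them transversally.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix integers $d_0,d_\infty\ge2$ and put $d=d_0+d_\infty-1$. Let $\Hq\subset\CC$ be a quasicircle, oriented counterclockwise.

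\begin{definition}
A \emph{$(d_0,d_\infty)$-critical quasicircle map} is a map $f$, holomorphic near $\Hq$, that restricts to an orientation-preserving homeomorphism of $\Hq$ and has a single critical point $c\in\Hq$, of the following type. A point close to $f(c)$ inside $\Hq$ has $d_0$ preimages close to $c$ inside $\Hq$, and a point close to $f(c)$ outside $\Hq$ has $d_\infty$ such preimages outside.
\end{definition}

The local degree at $c$ is then $d$. All maps below have these criticalities. We write $c_k=f^k(c)$.

Let $\Theta_N$ be the set of irrationals $\theta=[0;a_1,a_2,\dots]$ with all $a_n\le N$. A number is \emph{of bounded type} if it lies in some $\Theta_N$. The $n$th renormalization $\Ren^nf$ is the rescaled first return map of $f$ to the $n$th closest return arc about $c$. It is a commuting pair. Building on work of Petersen \cite{Pe04}, Lim \cite{Lim23a,Lim23b} constructed critical quasicircle maps for every rotation number of bounded type. He also showed that for rotation numbers in $\Theta_N$ the renormalizations converge to a compact set $\Att_N$, the \emph{horseshoe}, on which $\Ren$ acts as the full shift on $N$ symbols.

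\subsection{Earlier hyperbolicity theorems}

For critical circle maps, where $d_0=d_\infty$, convergence to the horseshoe of bounded type is due to de Faria and de Melo \cite{dF99,dFdM00}. Yampolsky \cite{Y02,Y03,Y16} proved hyperbolicity of the full horseshoe for cylinder renormalization, and Gaidashev and Yampolsky \cite{GY20} gave an approach through almost commuting pairs. For Siegel disks, where one criticality equals $1$, Dudko, Lyubich and Selinger \cite{DLS20} proved hyperbolicity of the periodic points of pacman renormalization. Dudko, Lim and Lyubich \cite{DLL26} recently proved rigidity of the full attractor for neutral quadratic polynomials.

The closest result to ours is Lim's theorem \cite[Theorem A]{Lim24}. For all $d_0,d_\infty\ge2$ and each rotation number with \emph{periodic} continued fraction, it provides a compact analytic operator, corona renormalization, with a hyperbolic fixed point and one unstable direction. Lim deduces that conjugacy classes with eventually periodic rotation number have codimension at most one. He leaves open whether the horseshoe is hyperbolic, whether this codimension equals one, and how the model family of rational maps meets the stable manifolds \cite[\S14]{Lim24}.

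\subsection{The main result}

We call two critical quasicircle maps, or two commuting pairs, \emph{$K$-conjugate} if a $K$-quasiconformal homeomorphism of $\CC$ conjugates them on their invariant curves and matches their critical points.

\begin{thmx}[Hyperbolicity of the horseshoe]\label{thm:A}
Let $d_0,d_\infty\ge2$ and $N\ge1$. There are an even integer $m$ and a complex Banach manifold $\Ban\supset\Att_N$ of holomorphic commuting pairs such that $R=\Ren^m$ extends to a compact analytic operator from a neighborhood of $\Att_N$ into $\Ban$, with the following properties.
\begin{enumerate}
\item There are constants $C>0$, $\nu<1$ and a continuous invariant splitting $T\Ban=E^s\oplus E^u$ over $\Att_N$ such that $\dim E^u=1$ and
\[
\|DR^n|_{E^s}\|\le C\nu^n,\qquad \|(DR^n|_{E^u})^{-1}\|\le C\nu^n\qquad(n\ge0).
\]
\item For $\zeta\in\Att_N$, the local stable manifold $\Ws(\zeta)$ is an analytic hypersurface consisting of $(d_0,d_\infty)$-critical commuting pairs with the rotation number of $\zeta$. There is $K>1$ such that a pair close to $\zeta$ lies on $\Ws(\zeta)$ if and only if it is $K$-conjugate to $\zeta$.
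\item If a critical quasicircle map $f$ has the same rotation number as $\zeta\in\Att_N$, then $\Ren^{mn}f\in\Ws(R^n\zeta)$ for all large $n$.
\end{enumerate}
\end{thmx}

Let $U$ be an annulus bounded by two Jordan curves and containing $\Hq$ as an essential curve, with $f$ holomorphic near $\overline U$. A \emph{Banach neighborhood} $\mathcal N$ of $f$ consists of the maps that are holomorphic in $U$, continuous on $\overline U$, uniformly close to $f$, and have a critical point of local degree $d$ near $c$. The next result establishes the structural instability conjectured in \cite[\S14.1]{Lim24} for all rotation numbers of bounded type.

\begin{corx}[Conjugacy classes have codimension one]\label{cor:B}
Let $f$ be a critical quasicircle map of bounded type. If $K>1$ is close to $1$ and $\mathcal N$ is small enough, then the maps in $\mathcal N$ that are $K$-conjugate to $f$ form an analytic submanifold $\mathcal S$ of codimension exactly one. Their invariant quasicircles move holomorphically. Moreover, $f$ is a limit of maps in $\mathcal N$ whose critical orbit is finite or leaves $U$.
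\end{corx}

For $t\in\CC^*$, let $F_t=tF_1$ be the rational map of degree $d$ that fixes $0$ and $\infty$ with local degrees $d_0$ and $d_\infty$, and sends $1$ to $t$ with local degree $d$. For each $\theta$ of bounded type, exactly one parameter $t(\theta)$ gives a critical quasicircle map with rotation number $\theta$ (Theorem \ref{thm:known}). We call $F_{t(\theta)}$ a \emph{model map}.

\begin{thmx}[Transversality and universal scaling]\label{thm:C}
Let $\theta$ be of bounded type.
\begin{enumerate}
\item The family $\{F_t\}$ is transversal to $\mathcal S$ at $F_{t(\theta)}$.
\item Suppose that $\theta$ is eventually periodic. There are an even integer $p$, a number $\delta$ with $|\delta|>1$, and a non-constant holomorphic curve of commuting pairs $\Upsilon$ with $\Ren^p\Upsilon(t)=\Upsilon(\delta t)$, all depending only on $d_0,d_\infty,\theta$, with the following property. Let $g_t$ be a holomorphic family through a critical quasicircle map $g_0$ with rotation number $\theta$, transversal to $\mathcal S$. Then there is $a\neq0$ such that
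\[
\Ren^{pn}g_{t/\delta^n}\longrightarrow\Upsilon(at)\quad\text{uniformly for small }t.
\]
\end{enumerate}
\end{thmx}

Our results have two limitations. We do not treat rotation numbers of unbounded type. Also, our local conjugacy classes are defined by conjugacies of small dilatation. Unlike \cite[Theorem A(3), Corollary B]{Lim24}, we do not assert that they contain every nearby map having an invariant quasicircle with the given rotation number.

\subsection{Passing to towers}

Lim counts unstable directions by studying the transcendental dynamics of the maps on the unstable manifold of a fixed point. Our argument is infinitesimal and does not use his hyperbolicity theorem. It has three steps.

First, we show that commuting pairs form a Banach manifold if the domains of the two maps overlap only in a small disk. The linearized commutation relation is then a small perturbation of a Cousin problem. No gluing is needed.

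Second, we prove that $DR$ has no non-zero bounded bi-infinite orbit over $\Att_N$. Such an orbit would deform a tower of commuting pairs. We show that the deformation is induced by a quasiconformal vector field, and that the tower has no invariant line field. This route to hyperbolicity goes back to Ma\~n\'e \cite{Ma77} and to Sacker and Sell \cite{SS94}. Smania \cite{Sm20} applied it to multimodal renormalization, using the horizontal vectors of Lyubich \cite{Ly99}. Towers, and the use of nearby critical points to rule out line fields, come from McMullen \cite{McM96,McM98}; see also \cite{Lim23b}. Our pairs have no polynomial-like structure, so we replace the usual pullback argument by a construction on the preimages of the critical point.

Third, we count unstable directions at a model map. By Runge's theorem, modulo the direction of the family $\{F_t\}$, every local perturbation is a limit of quasiconformal deformations supported in the basins of $0$ and $\infty$. Hence there is at most one unstable direction. Uniqueness of $t(\theta)$ shows, as in \cite{Lim24}, that there is at least one.

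\subsection{Outline}

Part 1 recalls known results and collects estimates for model maps. Part 2 constructs $\Ban$ and $R$. Part 3 treats towers. Part 4 counts unstable directions and proves the main results.

We write $B(z,r)$ for a Euclidean disk, $X^\varepsilon$ for the open $\varepsilon$-neighborhood of a set $X$, and $\omega=e^{2\pi i/d}$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive constants. The letters $b$ and $C$ denote small and large constants, which may change from line to line. We fix $N$ and put $\Att=\Att_N$.

\part{Preliminaries}

\section{Renormalization and model maps}

\subsection{Critical commuting pairs}

A \emph{critical commuting pair} $\zeta=(f_-,f_+)$ is based on a quasiarc $I=I_-\cup I_+$, where $I_-=[f_+(0),0]$ and $I_+=[0,f_-(0)]$. The map $f_\pm$ is holomorphic near $I_\pm$, embeds $I_\pm$ into $I$ preserving orientation, and has $0$ as its only critical point on $I_\pm$. The two maps commute near $0$. The criticalities are those of $f_-\circ f_+$ at $0$, with the left side of $I$ as the inside. We normalize by $f_+(0)=-1$. Pairs converge if their arcs converge in the Hausdorff metric and their maps converge uniformly near the limiting arcs. See \cite[\S6.1]{Lim24} for details.

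We use only even iterates of $\Ren$. Such an iterate is a first return map to a smaller arc about $0$, rescaled linearly. It is obtained by a succession of the moves $(f_-,f_+)\mapsto(f_-,f_-\circ f_+)$ and $(f_-,f_+)\mapsto(f_+\circ f_-,f_+)$, which preserve commutation. Thus for even $j$,
\begin{equation}\label{eq:words}
\Ren^j\zeta=\bigl(\lambda^{-1}W_-(\lambda z),\ \lambda^{-1}W_+(\lambda z)\bigr),\qquad\lambda=-W_+(0),
\end{equation}
where $W_\pm$ are \emph{words} in the \emph{letters} $f_\pm$.

Let $f$ be a critical quasicircle map with closest return times $q_n$. For even $n$, the pair $\Ren^nf$ is
\[
\bigl(f^{q_n}|_{[c_{q_{n-1}},c]},\ f^{q_{n-1}}|_{[c,c_{q_n}]}\bigr),
\]
written in the affine coordinate in which $c=0$ and $c_{q_{n-1}}=-1$.

\begin{theorem}[Lim]\label{thm:known}
Let $\theta\in\Theta_N$.
\begin{enumerate}
\item There is exactly one parameter $t(\theta)$ for which $F_t$ is a $(d_0,d_\infty)$-critical quasicircle map with rotation number $\theta$ on a curve through $1$. This curve separates $0$ from $\infty$. The conjugacy to the rotation is quasisymmetric, with dilatation bounded in terms of $d_0,d_\infty,N$.
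\item Two critical quasicircle maps with rotation number $\theta$ are quasiconformally conjugate on neighborhoods of their curves, and the conjugacy is $C^{1+\alpha}$-conformal on the curve for some $\alpha>0$.
\item There is a homeomorphism from $\{1,\dots,N\}^{\ZZ}$ onto a set $\Att$ of normalized critical commuting pairs that conjugates the shift to $\Ren$. It sends $(a_n)$ to a pair with rotation number $[0;a_1,a_2,\dots]$. If $f$ and $\zeta\in\Att$ have rotation number $\theta$ and $\Ren^{n_k}\zeta$ converges, where $n_k\to\infty$, then $\Ren^{n_k}f$ has the same limit.
\end{enumerate}
\end{theorem}

Item (1) is \cite[Corollary B, Theorem C]{Lim23a} together with \cite[Theorem B]{Lim23b}. Item (2) is \cite[Theorem F]{Lim23b}, and item (3) is \cite[Theorem K and \S7]{Lim23b}.

\subsection{Geometry of model maps}

Let $F$ be a model map with rotation number in $\Theta_N$, curve $\Hq$, and critical point $c=1$. The conjugacy to the rotation gives $\Hq$ an invariant \emph{combinatorial} metric. Let $\rho(x,s)$ be the Euclidean diameter of the arc of combinatorial radius $s$ about $x\in\Hq$.

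Quasisymmetry has two consequences that we use freely. If $x$ and $y$ are at combinatorial distance $\lesssim s$, then $\rho(x,s)\asymp\rho(y,s)$. For $t\le1$, the ratio $\rho(x,ts)/\rho(x,s)$ lies between two positive powers of $t$, up to constants. All statements in this subsection concern sufficiently small scales, at which the constants depend only on $d_0,d_\infty,N$.

\begin{lemma}\label{lem:koebe}
Let $x\in\Hq$, and suppose that $x,F(x),\dots,F^{k-1}(x)$ are at combinatorial distance at least $s$ from $c$. Then on $B(x,b\rho(x,s))$ the map $F^k$ is univalent, preserves $\Hq$ and each of its sides, and satisfies
\[
|(F^k)'|\asymp\rho(F^k(x),s)/\rho(x,s).
\]
\end{lemma}

\begin{proof}
Put $y=F^k(x)$. The critical values of $F^k$ are $0,\infty,c_1,\dots,c_k$. By hypothesis, none lies in the open arc of radius $s$ about $y$. Since $\Hq$ is a quasicircle, a disk $B$ about $y$ of radius $\asymp\rho(y,s)$ meets $\Hq$ only in this arc. So the inverse branch $g$ of $F^k$ with $g(y)=x$ is univalent on $B$.

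The half-size disk contains an arc about $y$ of radius $\asymp s$, and $g$ carries it to the arc of the same radius about $x$. Koebe's theorems now give univalence and the derivative estimate. A smaller disk about $y$, still of comparable size, meets $\Hq$ only in this last arc. On it, $g$ preserves both $\Hq$ and its complement. Finally, a point $z$ near $x$ can be joined to $x$ within its own side by a path of diameter $\lesssim|z-x|$. Since $F$ preserves the orientation of $\Hq$, the sides are preserved once $b$ is small.
\end{proof}

Let $l_n$ be the combinatorial length of $[c,c_{q_n}]$.

\begin{lemma}\label{lem:return}
There is $\varepsilon_0>0$ with the following property. Let $n$ be large and even, and put $r=|c_{q_{n-1}}-c|$. Let $x$ lie in one of the two arcs of $\Ren^nF$, let $q$ be the return time of this arc, and let $|z-x|<2\varepsilon_0r$. Then
\[
|(F^q)'(z)|\asymp(|z-c|/r)^{d-1},\qquad |F^j(z)-F^j(x)|\lesssim\rho(F^j(x),l_n)\quad(0\le j\le q).
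\]
\end{lemma}

\begin{proof}
The points $F(x),\dots,F^{q-1}(x)$ avoid the interior of the return arc, so they are at combinatorial distance at least $l_n$ from $c$. With $A=|F^{(d)}(c)|$, we have $\rho(F(x),l_n)\asymp Ar^d$ and $|F(z)-F(x)|\lesssim\varepsilon_0Ar^d$. Apply Lemma \ref{lem:koebe} to $F(x)$.
\end{proof}

Let $\tau$ be the deck transformation of $F$ near $c$ with $\tau'(c)=\omega$, and put $P=\Hq\cup\{0,\infty\}$.

\begin{lemma}\label{lem:bubbles}
\leavevmode
\begin{enumerate}
\item For each side of $\Hq$ there are an integer $j$ and a short arc of $\Hq$ ending at $c$ such that, for every $x\ne c$ in this arc, $\tau^j(x)$ lies on the given side at distance at least $b|x-c|$ from $\Hq$.
\item In the hyperbolic metric of $\widehat\CC\setminus P$, we have $\|DF(z)\|\ge1$ whenever $F(z)\notin P$. If in addition $z$ is near $c$ and $\dist(z,\Hq)\ge\eta|z-c|$, then $\|DF(z)\|\ge1+b(\eta)$, where $b(\eta)>0$.
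\end{enumerate}
\end{lemma}

\begin{proof}
Near $c$, the set $F^{-1}(\Hq)$ is a star with $2d$ arms, the images of the two half-arcs of $\Hq$ under powers of $\tau$. Of these, $2d_0-2>0$ lie inside $\Hq$ and $2d_\infty-2>0$ lie outside. Let $y$ be on such an arm, and suppose that $|y-x'|\ll|y-c|$ for some $x'\in\Hq$. Then $F(y)$ and $F(x')$ are points of $\Hq$ much closer to each other than to $c_1$. The arc of $\Hq$ joining them is comparably small, so the local inverse of $F$ at $x'$ lifts it to a path from $x'$ to $y$. This lift lies in $\Hq$, a contradiction. This proves (1).

The map $F:\widehat\CC\setminus F^{-1}(P)\to\widehat\CC\setminus P$ is a covering. So $\|DF\|$ is the reciprocal of the norm of the inclusion of the first set into the second. In the situation of (2), item (1) and the fact that both sides are quasidisks put $z$ within bounded hyperbolic distance of $F^{-1}(P)$. The inclusion then contracts by a definite factor \cite[Theorem 2.25]{McM94}.
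\end{proof}

\part{Commuting pairs}

\section{The renormalization operator}

\subsection{Bounds on the horseshoe}

Choose $\theta_*\in\Theta_N$ such that, for every $m$, each finite block of digits occurs in its expansion at positions in every residue class modulo $m$. Let $F_*$ be its model map. By Theorem \ref{thm:known}(3), for every $m$ the sequence $\Ren^{mn}F_*$ accumulates at every point of $\Att$. Passing to the limit in Lemma \ref{lem:return} and in $F_*\circ\tau=F_*$, we obtain $\kappa<1$ such that every $\zeta\in\Att$ has the following properties.

\begin{enumerate}[label=\textnormal{(B\arabic*)}]
\item\label{B1} The arc $I$ is a uniform quasiarc, and $|f_-(0)|\asymp1$.
\item\label{B2} The map $f_\pm$ is holomorphic on $I_\pm^{\varepsilon_0}$, where $|f_\pm'(z)|\asymp|z|^{d-1}$. Also $f_\pm(\omega z)=f_\pm(z)$ for $|z|<\varepsilon_0$.
\item\label{B3} For large even $j$ we have $|\lambda|\le C\kappa^j$ in \eqref{eq:words}. When $W_\pm$ is applied to a point of $\lambda\cdot I_\pm(\Ren^j\zeta)^{\varepsilon_0}$, each of its letters acts within distance $C\kappa^j$ of that letter's arc.
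\end{enumerate}

\begin{lemma}\label{lem:approach}
Let $f$ and $\zeta\in\Att$ have the same rotation number, and let $n\to\infty$ through even values. Then $\Ren^nf$ is eventually holomorphic on the sets $I_\pm(\Ren^n\zeta)^{\varepsilon_0}$, and $\Ren^nf-\Ren^n\zeta\to0$ uniformly there. In the plane of $f$, the orbit of any point of such a set stays, until its return, within $o(1)$ of the orbit of a point of the corresponding arc.
\end{lemma}

\begin{proof}
For a model map, this follows from Lemma \ref{lem:return}, Theorem \ref{thm:known}(3) and Vitali's theorem, even with $3\varepsilon_0/2$ in place of $\varepsilon_0$. In general, use the conjugacy of Theorem \ref{thm:known}(2), whose normalized rescalings at $c$ tend to the identity.
\end{proof}

\subsection{A manifold of commuting pairs}

For $\zeta\in\Att$ put
\[
D=B(0,M\varepsilon),\qquad U_\pm=I_\pm^\varepsilon\cup D.
\]
By \ref{B1} and \ref{B2}, we can fix $M$ so that for all small $\varepsilon$:
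\begin{enumerate}[label=\textnormal{(D\arabic*)}]
\item\label{D1} $U_\pm\subset I_\pm^{\varepsilon_0/2}$, $\ U_-\cap U_+=D$, and $\dist(U_-\setminus D,U_+\setminus D)\ge\varepsilon$;
\item\label{D2} $f_\pm(D)$ is compactly contained in $U_\mp\setminus\overline{U_\pm}$.
\end{enumerate}
Let $X$ be the affine Banach space of pairs of bounded holomorphic functions on $U_\pm$ with $f_\pm(z)=f_\pm(0)+O(z^d)$ and $f_+(0)=-1$. Let $Y$ be the space of bounded holomorphic functions on $D$ of the form $g(0)+O(z^d)$. By \ref{D2}, the commutator
\[
\Gamma(f_-,f_+)=f_+\circ f_--f_-\circ f_+
\]
is an analytic map from a neighborhood of $\zeta$ in $X$ to $Y$.

\begin{proposition}\label{prop:manifold}
If $\varepsilon$ is small, then $D\Gamma(\zeta)$ has a bounded right inverse for every $\zeta\in\Att$. Hence $\Gamma^{-1}(0)$ is an analytic submanifold of $X$ near $\zeta$.
\end{proposition}

\begin{proof}
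Constants in this proof do not depend on $\varepsilon$. We have
\[
D\Gamma(\zeta)(u_-,u_+)=A_-u_--A_+u_++u_+\circ f_--u_-\circ f_+,\qquad A_\pm=f_\mp'\circ f_\pm .
\]
Here $|A_\pm(0)|\asymp1$, and $A_\pm=A_\pm(0)+O(\varepsilon^d)$ on $D$. By the Neumann series, it suffices to find a bounded linear operator $g\mapsto u$ with $\|D\Gamma(\zeta)u-g\|\lesssim\varepsilon\|g\|$. For $g\equiv1$, take $u_-=-(-z)^d$ and $u_+=0$.

Now let $g(0)=0$. Since quasiarcs are porous, there is a point $p$ with $|p|\lesssim\varepsilon$ at distance at least $\varepsilon$ from $U_-\cup U_+$. The function $E(z)=(z/(z-p))^d$ is uniformly bounded on $U_\pm$. By the Schwarz lemma, $\tilde g=g/E$ satisfies $|\tilde g|\lesssim\|g\|$ on $D$.

Put $\chi(z)=\min\{1,\dist(z,U_-\setminus D)/\varepsilon\}$. This function is $0$ on $U_-\setminus D$ and $1$ on $U_+\setminus D$. Let $\psi$ be the Cauchy transform of $\tilde g\,\dbar\chi$ on $D$. Then $|\psi|\lesssim\|g\|$ everywhere, and $|\psi|\lesssim\varepsilon\|g\|$ on $f_\pm(D)$. Set
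\[
u_-=\frac{E\cdot(\chi\tilde g-\psi)}{A_-(0)},\qquad u_+=\frac{E\cdot((\chi-1)\tilde g-\psi)}{A_+(0)},
\]
where the terms containing $\tilde g$ are extended by zero outside $D$. Then $u_\pm$ is bounded and holomorphic on $U_\pm$, it is $O(z^d)$ at $0$, and $A_-(0)u_--A_+(0)u_+=g$ on $D$. The remaining terms of $D\Gamma(\zeta)u$ are $O(\varepsilon\|g\|)$.
\end{proof}

Fix such an $\varepsilon$. The domains chosen for $\zeta$ also serve for nearby points of $\Att$. Partition $\Att$ into finitely many small clopen pieces, and use one choice of domains on each piece, with $I_\pm^{\varepsilon/2}\subset U_\pm$ throughout the piece. Let $\Ban$ be the disjoint union of small neighborhoods of the pieces in the corresponding manifolds $\Gamma^{-1}(0)$. The arc of a pair in $\Att$ is the closure of the orbit of $0$, so $\Att$ embeds in $\Ban$. Tangent vectors carry the supremum norm.

Fix a large even $m$ such that $C\kappa^m<\varepsilon/4$ in \ref{B3}. The words in \eqref{eq:words} for $j=m$ are locally constant on $\Att$. So \eqref{eq:words} defines an analytic operator $R$ from a neighborhood of $\Att$ to $\Ban$. For $\xi$ near $\zeta$, the pair $R\xi$ is holomorphic and uniformly bounded on $I_\pm(R\zeta)^{\varepsilon_0}$. Hence $R$ is compact, and $DR$ sends bounded families of vectors near $\Att$ to precompact families. From now on, constants may depend on $\varepsilon$ and $m$.

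By Lemma \ref{lem:approach}, for large $n$ the formula $\Pi_ng=\Ren^{mn}g$, with the return times of $f$, defines an analytic map from a Banach neighborhood of $f$ to $\Ban$. Near $f$ it satisfies $\Pi_{n+1}=R\circ\Pi_n$.

\subsection{Words and holomorphic motions}

Let $\xi\in\Ban$. A word $W$ is \emph{admissible} at $z$ if, starting from $z$, each letter $f_\pm$ is applied at a point of $U_\pm$. The word \emph{visits} $z$ and its successive images. For $w\in T_\xi\Ban$, let $w_W$ be the derivative of $W$ in the direction $w$. On $D$, the words $f_-\circ f_+$ and $f_+\circ f_-$ are both admissible, and they give the same map and the same $w_W$. We call two words \emph{equivalent at $z$} if they differ by such exchanges.

\begin{lemma}\label{lem:exchange}
Let $W_1$ and $W_2$ be admissible at $z$. Assume that $W_1$ is shorter than $W_2$, or that they have equal length and $W_2(z)=0$. Then $W_2$ is equivalent at $z$ to an admissible word $V\circ W_1$. Every point visited by $W_1$ either is visited by $W_2$, or is the image under a letter of a point of $D$ visited by $W_2$.
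\end{lemma}

\begin{proof}
We use induction on the length of $W_1$. If the first letters agree, remove them. Otherwise $z\in D$. By \ref{D2} and the hypothesis, $W_2$ has a second letter, and this must be the first letter of $W_1$. If $W_1$ has length one, we are done after an exchange. If not, its second letter is forced as well, and we remove the first two letters from both words.
\end{proof}

\begin{lemma}\label{lem:motion}
There is $\varepsilon_1>0$ with the following property. Let $\xi_0$ be a point of $\Att$ or a pair $\Pi_nf$ with $n$ large. Let $\xi_t$ be a holomorphic family over a ball in a Banach space such that $\|R^j\xi_t-R^j\xi_0\|<\varepsilon_1$ for all $j\ge0$.
\begin{enumerate}
\item The arc of $\xi_0$ moves holomorphically and equivariantly. Each $\xi_t$ is a critical commuting pair with the rotation number and criticalities of $\xi_0$. It is $K_t$-conjugate to $\xi_0$, where $K_t\to1$ as $t\to0$.
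\item If $\xi_t=\Pi_ng_t$ for a holomorphic family with $g_0=f$, then for small $t$ the same conclusions hold for $g_t$ and the curve $\Hq$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\varepsilon_1$, the words $W_\pm$ defining $R^j\xi_t$ do not depend on $t$, and they are admissible at $0$. The words $W_+$ are longer and longer initial segments of the itinerary of $0\in I_+$ under $\xi_0$. Following this itinerary for $\xi_t$ gives points $x_k(t)$, $k\ge0$, holomorphic in $t$. By the choice of $m$, each letter is applied in a fixed compact subset of its domain.

The set $\{x_k(t)\}$ is infinite, since it contains the points $W_+(0)$, which are non-zero and tend to $0$. Suppose that $x_i(t)=x_k(t)$ with $i<k$. Repeating the word between these two times gives arbitrarily long words admissible at $x_i(t)$ that visit only a fixed finite set. By Lemma \ref{lem:exchange}, the set $\{x_k(t)\}$ would then be finite.

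Thus the points $x_k(t)$ form a holomorphic motion. By the $\lambda$-lemma \cite{MSS83}, it extends to the arc, equivariantly by continuity. Over each complex line it extends to the plane \cite{Sl91}, with dilatation tending to $1$ as $t\to0$. The lift of this isotopy near the critical point carries along the star of preimages of the arc, so the criticalities are constant.

In (2), the critical orbit of $g_t$ is defined forever and is infinite, because it is obtained by expanding the orbit $x_k(t)$. Its points are therefore distinct, and we conclude in the same way.
\end{proof}

\part{Towers}

\section{Geometry of towers}\label{sec:towers}

\subsection{The tower of a pair}

Fix $\zeta\in\Att$, and put $\zeta_n=R^n\zeta$ for $n\in\ZZ$. Define $\Lambda_0=1$ and $\Lambda_{n+1}=\lambda(\zeta_n)\Lambda_n$, where $\lambda$ is the scaling factor of $R$. Put $r_n=|\Lambda_n|$, so that $br_n\le r_{n+1}\le r_n/2$.

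The \emph{letters of level $n$} are the maps of $\zeta_n$ conjugated by $z\mapsto\Lambda_nz$, with domains $\Lambda_nU_\pm$. Their arc is denoted $I_n$. The \emph{tower} is the collection of letters of all levels. By \ref{B3}, an admissible word of level $n$ expands into an admissible word of any level $k<n$. We compose and compare words by expanding them to a common level.

Put $\Lq=\bigcup_nI_n$. Choose $n_i\to\infty$ with $\Pi_{n_i+n}F_*\to\zeta_n$ for every $n$, and view $F_*$ in the affine coordinate of $\Pi_{n_i}F_*$. Then each letter is a limit of iterates of $F_*$, and the curves $\Hq$ converge to the quasiline $\Lq$. Along a subsequence, the rescaled combinatorial metrics converge, so $\rho(x,s)$ makes sense on $\Lq$. We now write $l_n$ for the combinatorial length of the shorter half of $I_n$.

The sides of $\Hq$ and their hyperbolic metrics converge as well. Let $\sigma$ be the reciprocal of the hyperbolic density of $\CC\setminus\Lq$, extended by zero to $\Lq$. Thus $\sigma(z)\asymp\dist(z,\Lq)$. In the limit, Lemmas \ref{lem:koebe} and \ref{lem:bubbles} give the following.

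\begin{enumerate}[label=\textnormal{(T\arabic*)}]
\item\label{T1} Let $W$ be a word of level $k$ that follows the orbit of $x\in I_k$. Suppose that each letter acts at combinatorial distance at least $s$ from $0$, where $s\le l_k$. Then on $B(x,b\rho(x,s))$ the word $W$ is admissible and univalent, preserves $\Lq$ and its sides, and satisfies $|W'|\asymp\rho(W(x),s)/\rho(x,s)$.
\item\label{T2} Every letter $f$ maps points of $\Lq$ into $\Lq$ and satisfies $\sigma(f(z))\le|f'(z)|\sigma(z)$. If $\dist(z,\Lq)\ge\eta|z|$, the right side can be divided by $1+b(\eta)$.
\item\label{T3} For each $r>0$ and each side of $\Lq$, there are $x\in\Lq$ with $|x|=r$ and an integer $j$ such that $\omega^jx$ lies on that side, at distance at least $br$ from $\Lq$.
\end{enumerate}

For \ref{T1}, note that between two returns the orbit under $F_*$ stays outside the return arc, so Lemma \ref{lem:koebe} applies. Admissibility follows by applying that lemma to the initial segments of $W$ and decreasing $b$.

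\subsection{Preimages of the critical point}

Let $\Orb$ be the set of points that some admissible word, possibly empty, sends to $0$. If we cut such a word at its first visit to $0$, we get a \emph{landing word}. By \ref{B2}, its derivative at the starting point is non-zero.

\begin{lemma}\label{lem:landing}
Let $W_2$ be a landing word for $y$, and let $W_1$ be admissible at $y$ with $W_1'(y)\ne0$. Then, at any common level, $W_1$ is not longer than $W_2$, and Lemma \ref{lem:exchange} applies. In particular, $W_1(y)\in\Orb$. Moreover, $\omega\Orb=\Orb$.
\end{lemma}

\begin{proof}
If $W_1$ were longer, it would be equivalent to $V\circ W_2$ with $V$ non-empty. This would give $W_1'(y)=0$. For the last claim, let $y\ne0$ and take a letter $f$ of a very negative level. Then $f(\omega y)=f(y)\in\Orb$.
\end{proof}

A bounded Beltrami differential $\mu$ on $\CC$ is \emph{invariant} if $f^*\mu=\mu$ on the domain of every letter $f$. By \ref{B2}, it is then invariant under $z\mapsto\omega z$. A \emph{critical chart} is a univalent map $g:\DD\to\CC$ such that $g(0)\in\Orb$ and $g^*\mu$ is invariant under $z\mapsto\omega z$ for every invariant $\mu$. Linear maps are critical charts. The class of critical charts is preserved by multiplication by $\omega$ and by composition with univalent inverse branches of admissible words.

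\begin{lemma}\label{lem:charts}
There is $\Delta>0$ such that every $z\notin\Lq$ has a critical chart $g$ with $|g'(0)|\asymp\sigma(z)$ and with image in the hyperbolic ball of radius $\Delta$ about $z$.
\end{lemma}

\begin{proof}
We first claim that for $x\in\Lq$ and $r>0$, some admissible word $W$ maps a domain in $B(x,r)$ univalently onto a disk $B(0,r')$, with $|W'|\asymp r'/r$, preserving $\Lq$ and its sides.

Choose $s$ so that $\rho(x,s)$ is a small definite multiple of $r$. Choose a level $k$ so negative that $s<l_k$ and $x$ is far from the ends of $I_k$. With its ends identified, $I_k$ carries a rotation of bounded type. So an initial segment of the backward orbit of $0$ is $s$-dense and $bs$-separated. Apply \ref{T1} to a point of this segment within $s$ of $x$, and to the word that takes it to $0$. This proves the claim. In particular, $B(x,r)$ contains the image of a critical chart with derivative $\asymp r$.

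Now let $x\in\Lq$ be nearest to $z$, put $r=|z-x|$, and take $W$ and $r'$ from the claim. By \ref{T3}, there is $x'\in\Lq$ such that $B(0,r')$ contains a disk $\omega^jB(x',br')$ lying on the same side as $z$, at distance at least $br'$ from $\Lq$. Take a critical chart $g_1$ in $B(x',br')$ with derivative $\asymp r'$, and put $g=W^{-1}\circ(\omega^jg_1)$. The image of $g$ lies on the side of $z$, at distance $\asymp r$ from $\Lq$ and $\lesssim r$ from $z$. Since this side is a quasidisk, the hyperbolic distance to $z$ is bounded.
\end{proof}

\subsection{An expanding induced map}

\begin{lemma}\label{lem:steps}
There are constants $\eta>0$ and $\kappa_1<1$, a function $h(z)\asymp|z|$, and for each $z\ne0$ a word $G_z$, with the following properties.
\begin{enumerate}
\item $G_z$ has bounded length, and its level $k$ satisfies $r_k\asymp|z|$. It is admissible and univalent on $B(z,b|z|)$. Also $|G_z'(z)|\asymp1$ and $|G_z(z)|\lesssim|z|$.
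\item If $\dist(z,\Lq)<\eta|z|$, then $|G_z(z)|\le|z|$.
\item If $G_z(z)\notin\Lq$, then the inverse branch of $G_z$ taking $G_z(z)$ to $z$ is defined on the hyperbolic ball of radius $\Delta+1$ about $G_z(z)$. The word $G_z$ is admissible on its image.
\item $h(G_z(z))\le\kappa_1|G_z'(z)|\,h(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Points with $\dist(z,\Lq)<\eta|z|$.} Let $x\in\Lq$ be nearest to $z$, with $x\in I_k\setminus I_{k+1}$. Let $G_z$ be the word of level $k$ that follows $x$ until it first enters $I_{k+p}$. Its length is bounded in terms of $p$. Apply \ref{T1} with $s=l_{k+p}$. On $B=B(x,b\rho(x,s))$ we get, with constants independent of $p$,
\[
|G_z|\lesssim r_{k+p},\qquad|G_z'|\asymp r_{k+p}/\rho(x,s).
\]
Both $r_{k+p}/|x|$ and $\rho(x,s)/|x|$ tend to $0$ uniformly as $p\to\infty$. Fix $p$ so large that, on $B$,
\begin{equation}\label{eq:thin}
|G_z|\le|z|,\qquad|G_z|\le\tfrac12|G_z'|\,|z|.
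\end{equation}
The radius of $B$ is now $\asymp|z|$, and $|G_z'|\asymp1$. For small $\eta$, the point $z$ lies well inside $B$. The hyperbolic ball in (3) has Euclidean diameter $\lesssim\eta|z|$, so it lies in $G_z(B)$. Fix such an $\eta$. This gives (1)--(3).

\emph{Points with $\dist(z,\Lq)\ge\eta|z|$.} Let $G_z$ be the letter $f_+$ of the largest level $k$ with $r_k\ge L|z|$, where $L$ is a large constant. This letter maps a neighborhood of $0$ in $\Lambda_kD$ properly onto a disk of radius $\asymp r_k$ about its critical value, which lies on $\Lq$. The ball in (3) is simply connected, misses the critical value, and lies within distance $CL^{-d}r_k$ of it. So (1) and (3) hold for large $L$.

\emph{The function $h$.} Put $h(z)=\sigma(z)+\epsilon|z|$, with $\epsilon>0$ small. In the second case, \ref{T2} and (1) give
\[
\frac{h(G_z(z))}{|G_z'(z)|}\le\frac{\sigma(z)}{1+b(\eta)}+C\epsilon|z|.
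\]
Here $\sigma(z)\asymp|z|$, so (4) holds once $\epsilon$ is small. In the first case, \ref{T2} and \eqref{eq:thin} bound the same quotient by $\sigma(z)+\epsilon|z|/2$. Since $\sigma(z)\lesssim|z|$, this also gives (4).
\end{proof}

For $z=z_0$, put $z_{j+1}=G_{z_j}(z_j)$ as long as $z_j\ne0$. We call the words $G_{z_j}$ the \emph{steps} of $z$, and write $G^j$ for the composition of the first $j$ steps.

\begin{lemma}\label{lem:terminate}
If $z\in\Orb$, then $z_j=0$ for some $j$.
\end{lemma}

\begin{proof}
Let $W$ be a landing word for $z$, of level $n$, and suppose that the steps never end. We first show that the sequence $z_j$ is bounded. If not, take a large $T$ and let $j$ be the first index with $|z_{j+1}|>T$. By Lemma \ref{lem:steps}, we have $|z_j|\asymp T$ and $\dist(z_j,\Lq)\ge\eta|z_j|$.

Both $G^j$ and $W$ can be expanded at a level $k$ with $r_k\asymp T$. By \ref{B3}, the expansion of $W$ visits only points within $C\kappa^{m(n-k)}r_k$ of $\Lq$. Letters preserve $\Lq$ and have bounded derivative. So Lemmas \ref{lem:landing} and \ref{lem:exchange} give $\dist(z_j,\Lq)=o(T)$ as $T\to\infty$, a contradiction.

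Therefore all steps can be expanded at one fixed level. At that level $G^j$ has length at least $j$. For large $j$ this contradicts Lemma \ref{lem:landing}.
\end{proof}

\begin{proposition}\label{prop:nilf}
The set $\Orb$ is dense in $\CC$, and every invariant Beltrami differential vanishes.
\end{proposition}

\begin{proof}
Almost every point $z$ is sent to $\Lq$ by no admissible word. Fix such a point. By Lemma \ref{lem:steps}(3) and \ref{T2}, the inverse branch of each step maps the hyperbolic $(\Delta+1)$-ball about $z_{j+1}$ into that about $z_j$. So we can pull back by $G^j$ the critical chart at $z_j$ given by Lemma \ref{lem:charts}. By Koebe's theorem and Lemma \ref{lem:steps}(4), the resulting critical charts $g_j$ satisfy
\[
g_j(\DD)\subset B(z,C|g_j'(0)|),\qquad|g_j'(0)|\asymp\frac{\sigma(z_j)}{|(G^j)'(z)|}\le\kappa_1^jh(z).
\]
Thus $g_j(0)\to z$, which proves density.

Suppose in addition that $z$ is a Lebesgue point of an invariant $\mu$. Since $d\ge3$, we have $\omega^2\ne1$. So $g_j^*\mu$ has mean zero on every disk centered at $0$. On a fixed small disk, $\overline{g_j'}/g_j'$ is within $1/2$ of a constant of modulus one, and $\mu\circ g_j\to\mu(z)$ in $L^1$. Hence $\mu(z)=0$.
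\end{proof}

\section{Absence of bounded tangent orbits}

A \emph{tangent orbit} is a sequence of tangent vectors in which $DR$ sends each term to the next. For a map $W$ and a function $\alpha$, put
\[
\nabla_W\alpha=\alpha\circ W-W'\cdot\alpha.
\]
This is the perturbation of $W$ caused by conjugating with $z+t\alpha(z)$. If each letter $f$ of a word $W$ is perturbed by $\nabla_f\alpha$, then $W$ is perturbed by $\nabla_W\alpha$.

\begin{theorem}\label{thm:nobounded}
Every bounded bi-infinite tangent orbit over $\Att$ is zero.
\end{theorem}

\begin{proof}
Let $\hat w_n\in T_{\zeta_n}\Ban$, $n\in\ZZ$, be a tangent orbit with $\|\hat w_n\|\le1$. We use the tower of \S\ref{sec:towers}.

\smallskip\noindent\textbf{Step 1: a deformation of the tower.}
Put $\gamma_0=0$, and let $\gamma_{n+1}-\gamma_n$ be the derivative of $\log\lambda$ in the direction $\hat w_n$. These differences are bounded. For a letter $f$ of level $n$ and sign $\pm$, define
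\[
w_f(z)=\Lambda_n\hat w_{n,\pm}(z/\Lambda_n)+\nabla_f(\gamma_nz).
\]
Extend this to $w_W$, for admissible words $W$, by the chain rule. Differentiating \eqref{eq:words} shows that $w_W$ does not change when $W$ is expanded. It does not change under equivalence either. For a word of level $k$ and bounded length,
\begin{equation}\label{eq:short}
w_W=\nabla_W(\gamma_kz)+O(r_k).
\end{equation}

\smallskip\noindent\textbf{Step 2: a vector field on $\Orb$.}
For $y\in\Orb$ with landing word $W$, put $\alpha(y)=-w_W(y)/W'(y)$. In particular, $\alpha(0)=0$. By Lemma \ref{lem:landing}, any two landing words for $y$ are equivalent, so $\alpha$ is well defined. The same lemma and the chain rule give
\begin{equation}\label{eq:cohom}
\nabla_W\alpha(y)=w_W(y)
\end{equation}
whenever $W$ is admissible at $y\in\Orb$ and $W'(y)\ne0$.

Put $\gamma(z)=\gamma_n$ for $r_{n+1}<|z|\le r_n$. If $|z|\lesssim r_k$, then $|\gamma(z)-\gamma_k|\,|z|\lesssim r_k$. Let $\beta(y)=\alpha(y)-\gamma(y)y$, with $\beta(0)=0$. By \eqref{eq:short} and \eqref{eq:cohom}, we have $|\nabla_{G_y}\beta(y)|\lesssim|y|$. Lemma \ref{lem:steps} now gives, for $y_1=G_y(y)$,
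\[
\frac{|\beta(y)|}{h(y)}\le C+\kappa_1\frac{|\beta(y_1)|}{h(y_1)},
\]
where the last term is absent if $y_1=0$. By Lemma \ref{lem:terminate}, this recursion ends. Hence $|\beta(y)|\lesssim|y|$, and so
\begin{equation}\label{eq:linear}
|\alpha(y)-\gamma_ky|\lesssim r_k\qquad\text{for all }k\text{ and all }y\in\Orb\cap B(0,r_k).
\end{equation}

\smallskip\noindent\textbf{Step 3: the vector field is quasiconformal.}
We claim that on every disk $B=B(z,t)$ there is a holomorphic function $\varphi$ with
\begin{equation}\label{eq:approx}
|\alpha-\varphi|\le Ct\quad\text{on }\Orb\cap B.
\end{equation}
Follow the steps of $z$, and put $t_i=t|(G^i)'(z)|$ and $s_i=t_i/h(z_i)$. By Lemma \ref{lem:steps}(4), $s_{i+1}\ge s_i/\kappa_1$. Fix a small constant $s_*$, and let $j$ be the first index with $s_j\ge s_*$ or $z_j=0$. Then $\sum_{i<j}s_i\lesssim s_*$.

By Koebe's theorem, the step at $z_i$ has distortion $1+O(s_i)$ on $B(z_i,2t_i)$ for $i<j$. By induction, $G^j$ is admissible and univalent on $B$, with distortion at most $2$. Since $|z_j|\lesssim t_j$, we have $G^j(B)\subset B(0,r_k)$ for some $k$ with $r_k\asymp t_j$. By \eqref{eq:cohom} and \eqref{eq:linear}, the function
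\[
\varphi=\frac{\gamma_k\,G^j-w_{G^j}}{(G^j)'}
\]
satisfies \eqref{eq:approx}.

By \eqref{eq:approx}, the oscillation of $\alpha$ at every point of $\CC$ is zero. Since $\Orb$ is dense, $\alpha$ extends continuously to $\CC$, and \eqref{eq:approx} holds on all of $B$. Convolving with a smooth bump function at scale $t$ shows that the mollifications of $\alpha$ have uniformly bounded $\dbar$-derivative. Thus $\mu=\dbar\alpha$ belongs to $L^\infty$.

\smallskip\noindent\textbf{Step 4: conclusion.}
By continuity, $\nabla_f\alpha=w_f$ on the whole domain of each letter $f$. Since $w_f$ is holomorphic, $\mu$ is invariant, and it vanishes by Proposition \ref{prop:nilf}. So $\alpha$ is entire. By \eqref{eq:linear}, it is $O(|z|\log|z|)$ at infinity. Hence $\alpha(z)=az$ for a constant $a$.

It follows that $\hat w_n$ is the perturbation of $\zeta_n$ by $\nabla((a-\gamma_n)z)$. The normalization $f_+(0)=-1$ requires $\hat w_{n,+}(0)=0$, which forces $a=\gamma_n$. Therefore $\hat w_n=0$.
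\end{proof}

\part{Conclusion}

\section{Counting unstable directions}

\subsection{A dichotomy}

\begin{proposition}\label{prop:dichotomy}
There are a neighborhood $\mathcal U$ of $\Att$ and constants $C>0$, $\nu<1$ such that every tangent orbit $(w_n)_{n\ge0}$ over an orbit in $\mathcal U$ satisfies one of the following.
\begin{enumerate}
\item It is bounded, and $\|w_n\|\le C\nu^{n-k}\|w_k\|$ for all $n\ge k\ge0$.
\item It is unbounded, and there is $k_0$ such that $\|w_k\|\le C\nu^{n-k}\|w_n\|$ for all $n\ge k\ge k_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are an integer $L$ and a neighborhood $\mathcal U$, on which $DR$ is bounded, such that tangent orbits over $\mathcal U$ satisfy
\begin{equation}\label{eq:convex}
\|w_n\|\le\tfrac12\max_{|j-n|\le L}\|w_j\|.
\end{equation}
Otherwise there would be longer and longer segments, closer and closer to $\Att$, of maximal norm $1$ and of norm greater than $1/2$ in the middle. By compactness of $DR$, a subsequence would converge to an orbit contradicting Theorem \ref{thm:nobounded}.

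Put $\nu=2^{-1/L}$. If the orbit is bounded, let $M_k=\sup_{n\ge k}\|w_n\|$. By \eqref{eq:convex}, $M_{k+L}\le M_k/2$. So $M_k$ is attained before time $k+L$, and $M_k\lesssim\|w_k\|$. This gives (1).

If the orbit is unbounded, call $k$ a record time if $\|w_k\|\ge\|w_j\|$ for all $j\le k$. Take a record time $k_0\ge L$. By \eqref{eq:convex}, there are record times $k_0<k_1<\cdots$ with gaps at most $L$ and with $\|w_{k_{i+1}}\|\ge2\|w_{k_i}\|$. For $k_i\le n\le k_{i+1}$ we have $\|w_n\|\le\|w_{k_{i+1}}\|\lesssim\|w_n\|$. This gives (2).
\end{proof}

If the orbit of $\xi$ stays in $\mathcal U$, let $E^s(\xi)\subset T_\xi\Ban$ be the space of vectors with bounded orbit. By (1), it is closed and uniformly contracted.

\subsection{Perturbations of quasicircle maps}

Let $f$ have rotation number in $\Theta_N$. Let $\mathcal V(f)$ be the space of germs $v$, holomorphic near $\Hq$, with $v(z)=v(c)+O((z-c)^d)$. By Lemma \ref{lem:approach}, the vectors
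\[
D\Pi_n(v)=\tfrac{d}{dt}\Pi_n(f+tv)\big|_{t=0}
\]
are defined for large $n$. They form a tangent orbit over $\mathcal U$. We call $v$ \emph{stable} if this orbit is bounded.

A perturbation of the two return maps in the plane of $f$, keeping the critical point at $c$, \emph{represents} a tangent vector at $\Pi_nf$. To obtain this vector, subtract $\nabla(\gamma(z-c))$, with $\gamma$ chosen to restore the normalization, and rescale. For example, $D\Pi_n(v)$ is represented by the functions $v_q$, where $q$ runs over the two return times and
\[
v_k=\sum_{j<k}\bigl((f^{k-1-j})'\circ f^{j+1}\bigr)\cdot\bigl(v\circ f^j\bigr).
\]

\begin{lemma}\label{lem:horizontal}
Let $\alpha$ be continuous near $c$, with $\dbar\alpha$ bounded and $\alpha(c)=0$. A tangent orbit over $(\Pi_nf)$ that is represented by $\nabla\alpha$ for all large $n$ is bounded.
\end{lemma}

\begin{proof}
For small $r$, the Cauchy transform of the restriction of $\dbar\alpha$ to $B(c,2r)$ is $O(r)$. Its difference from $\alpha$ is holomorphic on $B(c,r)$, with second derivative $O(1/r)$. Hence $\alpha(z)=\gamma_r(z-c)+O(r)$ on $B(c,r)$ for some constant $\gamma_r$. Take $r$ comparable to the size of the return arc. The linear term represents the zero vector, and the error term represents a bounded vector.
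\end{proof}

\begin{lemma}\label{lem:lift}
For large $n$ and every $w\in T_{\Pi_nf}\Ban$, there is $v\in\mathcal V(f)$ such that $D\Pi_j(v)-DR^{j-n}w$ is bounded as $j\to\infty$.
\end{lemma}

\begin{proof}
Let $J_\pm\subset\Hq$ be the arcs of $\Pi_nf$, with return times $q_\pm$. Put $J=J_-\cup J_+$ and $Q=q_-+q_+$. View $w$ as a perturbation $(w_-,w_+)$ of the return maps. The points $c_0,\dots,c_{Q-1}$ cut $\Hq$ into the arcs $f^j(J_\pm)$, $0\le j<q_\pm$.

A \emph{piecewise germ} assigns a holomorphic germ to each closed arc of a finite partition of $\Hq$. Let $[u]_j$ be the jump of a piecewise germ $u$ at $c_j$; it is a holomorphic germ at $c_j$. Define
\[
v^0=\frac{w_\pm}{(f^{q_\pm-1})'\circ f}\ \text{ on }J_\pm,\qquad v^0=0\ \text{ on the other arcs}.
\]
Then $v^0_{q_\pm}=w_\pm$ on $J_\pm$. Choose a piecewise germ $\psi$ whose only jumps are at $c_1,\dots,c_{Q-1}$, and are given by descending induction:
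\[
[\psi]_Q=0,\qquad f'\cdot[\psi]_j=[v^0]_j+[\psi]_{j+1}\circ f\quad(1\le j<Q).
\]
Such a $\psi$ exists because $f'(c_j)\ne0$ for $j\ge1$ and the additive Cousin problem is solvable on planar domains. It has no jump in the interior of $J$. Let $\psi_J$ be its germ along $J$, and subtract a constant so that $\psi_J(c)=0$.

The piecewise germ $v=v^0+\nabla_f\psi$ has no jump except possibly at $c$, and
\begin{equation}\label{eq:lift}
v_{q_\pm}=w_\pm+\nabla\psi_J\quad\text{along }J_\pm.
\end{equation}
On the two sides of $c$, the iterate $f^Q$ is the composition of the two return maps in the two possible orders. Since $w$ is tangent to the commutation relation, \eqref{eq:lift} shows that $[v_Q]_0=0$. On the other hand, $[v_Q]_0=((f^{Q-1})'\circ f)\cdot[v]_0$. So $v$ has no jump at all.

On $J_-$, each of $v^0$, $\psi\circ f$ and $f'\psi$ is a constant plus $O((z-c)^d)$. Hence $v\in\mathcal V(f)$. For large $j$, \eqref{eq:lift} and Lemma \ref{lem:approach} show that $D\Pi_j(v)-DR^{j-n}w$ is represented by $\nabla\psi_J$. Apply Lemma \ref{lem:horizontal}.
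\end{proof}

\subsection{Perturbations of model maps}

Let $F=F_{t(\theta)}$ with $\theta\in\Theta_N$. The function $F$ itself belongs to $\mathcal V(F)$, and it spans the tangent line of the family $\{F_t\}$.

\begin{lemma}\label{lem:runge}
Every $v\in\mathcal V(F)$ is the sum of a stable germ and a multiple of $F$.
\end{lemma}

\begin{proof}
After subtracting a multiple of $F$, we may write $v=F'u$, with $u$ holomorphic near $\Hq$ and $u(1)=0$. Since $\Hq$ separates $0$ from $\infty$, Runge's theorem approximates $u$, uniformly on an annulus about $\Hq$, by Laurent polynomials vanishing at $1$. For a fixed large $n$, the operator $D\Pi_n$ is continuous in the supremum norm on this annulus, and the subspace $E^s(\Pi_nF)+\CC\,D\Pi_n(F)$ is closed. So we may assume that $u$ is a Laurent polynomial.

Let $\chi$ be a smooth function that vanishes near $0$ and $\infty$ and equals $1$ outside small neighborhoods of these points in their basins. Every orbit of $F$ meets the support of $\mu_0=u\,\dbar\chi$ a uniformly bounded number of times. Therefore
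\[
\mu=-\sum_{k\ge0}(F^k)^*\mu_0
\]
is bounded. It vanishes near $0$ and $\infty$, and $F^*\mu-\mu=\mu_0$. Let $\alpha$ solve $\dbar\alpha=\mu$, with $\alpha(0)=\alpha(1)=0$ and $\alpha(z)=O(z)$ at infinity. Put $a=\alpha(c_1)/c_1$ and
\[
Z=\frac{\alpha\circ F-aF}{F'}-\alpha-\chi u.
\]
Away from the critical points and poles of $F$, we have $\dbar Z=F^*\mu-\mu-\mu_0=0$. The function $Z$ is bounded near the finite poles of $F$, tends to $0$ at $0$, and is $O(z)$ at infinity. Since $\alpha$ has modulus of continuity $r\log(1/r)$, the choice of $a$ also gives $Z(z)\to0$ as $z\to1$.

Thus $Z$ is an affine function vanishing at $0$ and $1$, so $Z=0$. Near $\Hq$ this says that $v+aF=\nabla_F\alpha$. By Lemma \ref{lem:horizontal}, $v+aF$ is stable.
\end{proof}

\begin{proposition}\label{prop:count}
The tangent orbit $e_n=D\Pi_n(F)$ is unbounded, and for large $n$
\[
T_{\Pi_nF}\Ban=E^s(\Pi_nF)\oplus\CC e_n.
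\]
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:lift} and \ref{lem:runge}, the two summands span the tangent space. Suppose that $(e_n)$ is bounded. Then $E^s(\Pi_nF)$ is the whole tangent space for all large $n$. By Proposition \ref{prop:dichotomy}, a fixed iterate of $R$ contracts neighborhoods of uniform size along this precompact orbit. So Lemma \ref{lem:motion} applies to $\Pi_nF_t$ for $t$ near $t(\theta)$. All these $F_t$ are then $(d_0,d_\infty)$-critical quasicircle maps with rotation number $\theta$. This contradicts Theorem \ref{thm:known}(1).
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{prop:count} to $F_*$, and put $\xi_n=\Pi_nF_*$. By Proposition \ref{prop:dichotomy}, for large $n$ the unit vector $\hat e_n=e_n/\|e_n\|$ is uniformly expanded and $E^s(\xi_n)$ is uniformly contracted. Since $DR$ is bounded, the distance from $\hat e_n$ to $E^s(\xi_n)$ is bounded below. So the projections associated with the splitting at $\xi_n$ are uniformly bounded.

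Given $\zeta\in\Att$, choose $n_i$ with $\xi_{n_i+j}\to R^j\zeta$ for all $j\in\ZZ$. By compactness of $DR$, the vectors $e_{n_i+j}/\|e_{n_i}\|$ converge along a subsequence to a bi-infinite tangent orbit $(e_j^\zeta)$. It satisfies
\[
\|e^\zeta_0\|=1,\qquad\|e^\zeta_k\|\le C\nu^{n-k}\|e^\zeta_n\|\quad(n\ge k).
\]
Put $E^u(\zeta)=\CC e_0^\zeta$. Any $w\in T_\zeta\Ban$ is a limit of tangent vectors at $\xi_{n_i}$. Decomposing these vectors and passing to the limit gives $T_\zeta\Ban=E^s(\zeta)\oplus E^u(\zeta)$.

By Theorem \ref{thm:nobounded}, $E^u(\zeta)$ is exactly the space of vectors with a bounded backward orbit over $\Att$. So the splitting is independent of the choices and invariant. Like every uniformly hyperbolic splitting, it is continuous. This proves (1).

We now use the stable manifold theorem for compact hyperbolic sets of analytic operators; see, for instance, \cite[\S2]{dFdMP06}. It gives analytic local stable and unstable manifolds of uniform size, tangent to $E^s$ and $E^u$. We take $\Ws(\zeta)$ so small that its orbits stay $\varepsilon_1$-close to the orbit of $\zeta$. There is then $\varepsilon_2>0$ such that $\Ws(\zeta)$ contains every pair whose orbit stays $\varepsilon_2$-close to that of $\zeta$. Its tangent space at $\xi$ is $E^s(\xi)$.

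Item (3) now follows from Lemma \ref{lem:approach}. Lemma \ref{lem:motion} gives all of (2), except that $K$-conjugate pairs lie on $\Ws(\zeta)$.

So let $\xi$ be $K$-conjugate to $\zeta$, and suppose that $\|R^j\xi-R^j\zeta\|<\varepsilon_2$ for $j<n$. Then $R^n\xi$ is holomorphic and uniformly bounded on $I_\pm(R^n\zeta)^{\varepsilon_0}$. It is conjugate to $R^n\zeta$ by a $K$-quasiconformal map fixing $0$ and $-1$. Such a map is close to the identity if $K$ is close to $1$, so $R^n\xi-R^n\zeta$ is small on the arcs. By Montel's theorem, the identity theorem and compactness of $\Att$, we get $\|R^n\xi-R^n\zeta\|<\varepsilon_2$, for a choice of $K$ independent of $n$. By induction, $\xi\in\Ws(\zeta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Take $\zeta\in\Att$ with the rotation number of $f$, fix a large $n$, and put $\mathcal S=\mathcal N\cap\Pi_n^{-1}(\Ws(R^n\zeta))$. By Lemma \ref{lem:lift}, applied to a vector outside $E^s(\Pi_nf)$, some germ $v\in\mathcal V(f)$ is not stable.

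Write $v=v(c)+(z-c)^du$, and approximate $u$ near $\Hq$ by rational functions with poles outside $\overline U$. Since the spaces $E^s$ are closed, a close approximation gives a vector tangent to $\mathcal N$ that is not stable. Thus $\Pi_n$ is transversal to the stable manifold at $f$, and $\mathcal S$ is a submanifold of codimension one.

By Lemma \ref{lem:motion}, the curve $\Hq$ moves holomorphically over $\mathcal S$, and the maps in $\mathcal S$ are $K$-conjugate to $f$ if $\mathcal N$ is small. Conversely, let $g\in\mathcal N$ be $K$-conjugate to $f$. If $K$ is close to $1$ and $n$ is large, then $\Pi_ng$ is conjugate to $R^n\zeta$ with dilatation close to $1$. By Theorem \ref{thm:A}(2), $g\in\mathcal S$.

Finally, suppose that every map near $f$ had an infinite critical orbit contained in $U$. These orbits would form a holomorphic motion, so all maps near $f$ would be $K$-conjugate to $f$. This is impossible, since $\mathcal S$ has codimension one.
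\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Vectors tangent to $\mathcal S$ have bounded orbits, so (1) follows from Proposition \ref{prop:count}.

For (2), take $N$ minimal, and let $p$ be the least common multiple of $m$ and the eventual period of $\theta$. Then $\Ren^{pn}g_0$ converges to a fixed point in $\Att$ of $T=R^{p/m}$. Let $\delta$ be its unstable eigenvalue. Choose analytic coordinates $(x,y)\in E^s\times\CC$ in which the stable manifold is $\{y=0\}$, the unstable manifold is $\{x=0\}$, and $T(0,y)=(0,\delta y)$. Put $\Upsilon(y)=(0,y)$. In an adapted norm, for some $\nu_1<1$,
\[
T(x,y)=\bigl(x',\,\delta y\,(1+e(x,y))\bigr),\qquad\|x'\|\le\nu_1\|x\|,\quad|e(x,y)|\lesssim\|x\|.
\]
For a fixed large $n_0$, write $\Ren^{pn_0}g_t=(x(t),y(t))$. Then $y(0)=0$, and $y'(0)\ne0$ by transversality. Let $(x_j,y_j)$ be the orbit of the point with parameter $t/\delta^n$. For small $t$, it stays in the chart for $n-n_0$ steps, and
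\[
y_{n-n_0}=\delta^{n-n_0}\,y(t/\delta^n)\prod_{j<n-n_0}\bigl(1+e(x_j,y_j)\bigr),\qquad\|x_j\|\le\nu_1^j\|x_0\|.
\]
As $n\to\infty$, each factor converges to its value along the orbit of $(x(0),0)$. By dominated convergence, the product tends to a non-zero constant. Hence $(x_{n-n_0},y_{n-n_0})\to(0,at)$ with $a\ne0$.
\end{proof}

\section{Some remarks and questions}

\subsection{Splitting the critical point}

In \cite[\S14.3]{Lim24}, Lim explains why his fixed points have $d-1$ unstable directions when the critical point is allowed to split. The same holds for the horseshoe. In the definition of $\Ban$, replace the conditions $f_\pm(z)=f_\pm(0)+O(z^d)$ by the normalization $f_+^{(d-1)}(0)=0$, and call the resulting space $\Ban_{\mathrm{full}}$.

\begin{proposition}
The space $\Ban_{\mathrm{full}}$ is a Banach manifold near $\Att$, the operator $R$ extends to it, and $\Att$ is uniformly hyperbolic in it with $d-1$ unstable directions.
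\end{proposition}

\begin{proof}
Modulo $Y$, we have $D\Gamma(\zeta)u=A_-(0)u_--A_+(0)u_+$. With Proposition \ref{prop:manifold}, this gives a bounded right inverse on all bounded holomorphic functions on $D$. It also shows that the coefficients of $z,\dots,z^{d-2}$ in $w_+$ are coordinates on $T\Ban_{\mathrm{full}}/T\Ban$. Equivalently, we may use the coefficients $p_j$ of $z^{-j}$, $1\le j\le d-2$, in $(w_+-w_+(0))/f_+'$.

Extend $R$ by composing the same words and restoring the normalization with an affine map. The polar part above is unchanged if we post-compose $f_+$ with a perturbed univalent map, or add $\nabla\alpha$ with $\alpha$ affine. So $DR$ multiplies $p_j$ by $\lambda^{-j-1}$. The action on $T\Ban_{\mathrm{full}}/E^s$ is therefore block triangular with uniformly expanding diagonal blocks. Since $E^s$ is uniformly contracted, the graph transform gives an invariant expanding complement, of dimension $d-1$.
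\end{proof}

\subsection{Parameter self-similarity}

Lim conjectures that the bifurcation locus of $\{F_t\}$ is asymptotically self-similar at $t(\theta)$ for periodic $\theta$, and he names two obstacles \cite[\S14.2]{Lim24}. Theorem \ref{thm:C} removes the first and identifies the scaling factor. The second, a description of the bifurcation locus inside the unstable manifold, is not addressed here.

\subsection{Unbounded type}

We expect Theorem \ref{thm:A} to have an analog for all irrational rotation numbers. Our proof uses bounded type in two essential ways: through the geometric bounds of Theorem \ref{thm:known}, and through the compactness of $\Att_N$. An extension along these lines would need bounds independent of $N$, together with a version of Theorem \ref{thm:nobounded} for towers with parabolic levels.

\end{document}
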